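\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\newcommand{\co}{\colon\thinspace}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\HMhat}{\widehat{\mathit{HM}}}
\newcommand{\HMred}{\mathit{HM}_{\mathrm{red}}}
\DeclareMathOperator{\SW}{SW}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\title{Complexity of level sets in algebraic surfaces, with applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A generic Morse function sweeps out a 4-manifold by 3-manifolds that change one surgery at a time. We show that no finite list of 3-manifolds suffices to sweep out all closed simply connected smooth 4-manifolds, even if arbitrarily many $S^1\times S^2$ summands are allowed. In fact, any such list fails for the smooth hypersurfaces of large degree in $\CP^3$. The last section applies the method to Kirby diagrams and to splittings along homology spheres.
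\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{intro}
Many descriptions of a manifold begin with a generic map to a space of lower dimension, and they are most useful when the fibers of that map are simple. Gromov \cite{G1,G2} took up the problem of determining which manifolds force the fibers to be complicated. His lower bounds come from the fundamental group or from the cohomology ring, and they apply to certain simply connected manifolds of dimension six. For simply connected 4-manifolds, the most basic form of the problem is the following. \emph{Is there a finite list of 3-manifolds such that every closed simply connected smooth 4-manifold has a generic Morse function whose regular levels have all of their components on the list?}

Algebraic topology suggests that there is. A single finite list serves for all connected sums of $\CP^2$, $S^2\times S^2$ and the $K3$ surface, with either orientation, and by Freedman's theorem \cite{F} these account for every known homeomorphism type of closed simply connected smooth 4-manifold.

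We prove that the answer is no. Let $X_d\subset\CP^3$ be a smooth hypersurface of degree $d$. Given any finite list, once $d$ is large, every generic Morse function on $X_d$ has a regular level with a component that is not on the list, and is not obtained from a member of the list by connected sum with copies of $S^1\times S^2$ (Corollary~\ref{cicor}). This follows from Theorem~\ref{mainthm}, which applies to every simply connected minimal surface of general type. It bounds a Floer-theoretic complexity of the levels from below, linearly in the divisibility of the canonical class. The phenomenon belongs to the smooth category. For odd $d$, the manifold $X_d$ is homeomorphic to a connected sum of copies of $\CP^2$ and $\overline{\CP}{}^2$, and for every $d$ the manifold $X_d\#\CP^2$ is diffeomorphic to such a sum \cite{MM}. These sums have generic Morse functions whose regular levels are all 3-spheres.

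Section~\ref{splitsec} gives a numerical restriction on a single splitting of a surface of general type. Section~\ref{sweepsec} shows that a sweepout by simple 3-manifolds must violate this restriction somewhere. Section~\ref{refinedsec} has sharper estimates for homology spheres. Our results concern the diffeomorphism types of the levels. They do not show that the Heegaard genus of the levels must be large, and so they do not decide whether simply connected 4-manifolds have multisections of bounded genus in the sense of \cite{IN}.

\begin{df}
A Morse function is \emph{generic} if its critical values are distinct. A \emph{level component} is a connected component of the preimage of a regular value. The \emph{core} of a closed connected oriented 3-manifold $Y'$ is the manifold $Y$ such that $Y'=Y\#n(S^1\times S^2)$ with $n$ as large as possible.
\end{df}

Manifolds are smooth and oriented throughout. A \emph{splitting} $X=X_1\cup_{Y'}X_2$ of a closed connected 4-manifold is a decomposition into two compact pieces with connected common boundary $Y'$, which is oriented as $\partial X_1$. If $X$ is simply connected, every level component gives a splitting. For a compact 4-manifold $Z$, let $b^+(Z)$ and $b^-(Z)$ be the numbers of positive and negative eigenvalues of the intersection form on $H_2(Z;\R)$, and put
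\[v(Z)=5b^+(Z)-b^-(Z).\]
If $X$ is a simply connected complex surface with canonical class $K$, then
\begin{equation}\label{vX}
v(X)=2\chi(X)+3\sigma(X)-4=K^2-4.
\end{equation}
One may think of $v(X_1)$ as the share of $K^2$ that lies in $X_1$. We will see that a sweepout accumulates this share gradually, whereas a simple 3-manifold can cut off only certain widely spaced amounts of it.

\section{Splitting a surface of general type}\label{splitsec}
Suppose that a simply connected minimal surface of general type is split along a homology sphere $Y$, with $b^+$ large on both sides. Donaldson \cite{D} proved that $Y$ cannot be $S^3$. In the language of Floer homology, the piece $X_1$ defines a nonzero element of the reduced Floer homology of $Y$, and for $S^3$ this group is trivial. The degree of that element is $\frac14\left((K|_{X_1})^2-v(X_1)\right)$. If $K$ is divisible by $m$, then $(K|_{X_1})^2$ is a multiple of $m^2$. So when the reduced Floer homology of $Y$ is concentrated in small degrees, $v(X_1)$ has to be close to a multiple of $m^2$. This section extends that observation to arbitrary 3-manifolds, with an error that depends only on the core.

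We begin by stating the results from gauge theory that will be used. For a closed 4-manifold $X$ with $b^+(X)>1$, a spin$^c$ structure $\fs$, and $\alpha\in\Lambda^aH_1(X;\Q)$, let $\SW_X(\fs;\alpha)$ be the Seiberg--Witten invariant obtained by evaluating the class determined by $\alpha$ on the moduli space. It is zero unless that space has expected dimension $a$. Write $\SW_X(\fs)=\SW_X(\fs;1)$.
\begin{enumerate}
\item[(S1)] If $X$ is a minimal surface of general type, then $K^2>0$, and $\SW_X(\fs)\neq0$ exactly when $\fs$ is the canonical spin$^c$ structure or its conjugate \cite{W}, \cite[Theorem~7.4.1]{Mo}.
\item[(S2)] If $X$ is simply connected and $\SW_X$ is not identically zero, then every embedded sphere of square zero in $X$ is nullhomologous \cite{FS}, \cite[Theorem~2.4.6]{GS}.
\item[(S3)] Suppose $X$ is obtained from $X'$ by surgery on a circle $\gamma$ whose class generates a $\Z$ summand of $H_1(X';\Z)$, and suppose $\fs$ and $\fs'$ agree away from the surgery. Then $\SW_{X'}(\fs';\gamma\wedge\alpha)=\pm\SW_X(\fs;\bar\alpha)$, where $\bar\alpha$ is the image of $\alpha$ in $\Lambda^*H_1(X;\Q)$ \cite[Section~2]{OS}.
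\end{enumerate}

The remaining results are due to Kronheimer and Mrowka \cite{KM}, and we use rational coefficients. A closed connected 3-manifold $Y$ with a spin$^c$ structure $\ft$ has a monopole Floer group $\HMhat(Y,\ft)$, which contains the reduced group $\HMred(Y,\ft)=\operatorname{im}j_*$. Let $Z$ be a compact connected 4-manifold with boundary $Y$, let $\fs$ be a spin$^c$ structure on $Z$, and let $\alpha\in\Lambda^aH_1(Z;\Q)$. Removing a ball from $Z$ and applying the resulting cobordism map to $1\in\HMhat(S^3)$ gives the relative invariant
\[\psi(Z,\fs;\alpha)\in\HMhat(Y,\fs|_Y).\]
\begin{enumerate}
\item[(F1)] The sum $\bigoplus_\ft\HMred(Y,\ft)$ is finite dimensional \cite[Sections~3.1 and~3.6]{KM}.
\item[(F2)] If $b^+(Z)\geq1$, then $\psi(Z,\fs;\alpha)\in\HMred(Y,\fs|_Y)$ \cite[Sections~3.5 and~3.6]{KM}.
\item[(F3)] Let $X=Z_1\cup_YZ_2$ with $b^+(Z_2)\geq2$. Let $\fs_i$ be spin$^c$ structures on $Z_i$ that agree on $Y$, and let $\alpha_i\in\Lambda^{a_i}H_1(Z_i;\Q)$. Then there is a linear functional $\lambda$ on $\HMhat(Y,\fs_1|_Y)$ such that
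\[\lambda\bigl(\psi(Z_1,\fs_1;\alpha_1)\bigr)=\sum_{\fs|_{Z_1}=\fs_1,\ \fs|_{Z_2}=\fs_2}\SW_X(\fs;\alpha_1\wedge\alpha_2).\]
This is the composition law of \cite[Sections~3.5, 3.6 and~27]{KM}, taken one pair of spin$^c$ structures at a time.
\item[(F4)] If $c_1(\ft)$ is torsion, then $\HMhat(Y,\ft)$ and $\HMred(Y,\ft)$ are graded by $\Q$. If moreover $\fs|_Y=\ft$, then $\psi(Z,\fs;\alpha)$ has degree
\[\tfrac14\left(c_1(\fs)^2-2\chi(Z)-3\sigma(Z)+2\right)-a.\]
Here the grading of \cite[Section~28.3]{KM} has been shifted by a constant depending only on $b_1(Y)$.
\end{enumerate}

\begin{df}[Complexity]\label{cdef}
For a closed connected 3-manifold $Y$, let $N(Y)\geq1$ be the exponent of the torsion subgroup of $H^2(Y;\Z)$. The \emph{complexity} $c(Y)$ is the largest of the following numbers, taken over both orientations of $Y$:
\begin{enumerate}
\item $b_1(Y)$ and $N(Y)$;
\item the absolute values of the degrees in which $\HMred(Y,\ft)\neq0$, for $c_1(\ft)$ torsion;
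\item the integers that divide a nontorsion class $c_1(\ft)$ for which $\HMred(Y,\ft)\neq0$.
\end{enumerate}
It is finite by (F1), and it is at least $1$.
\end{df}

\begin{rmk}\label{squarermk}
The square in (F4) is a rational number, defined as follows. Suppose $h\in H^2(Z;\Z)$ restricts to a torsion class on $Y$, and put $N=N(Y)$. Then $Nh$ has a lift $\tilde h\in H^2(Z,Y;\Z)$, and $h^2=\frac1N\langle\tilde h\cup h,[Z,Y]\rangle$. In particular, $h^2\in\frac1N\Z$.
\end{rmk}

For the rest of this section, $X$ is a simply connected minimal surface of general type with $b^+(X)>1$, and $K=mH$ for a positive integer $m$ and a class $H\in H^2(X;\Z)$. Since $K^2>0$, we have $K^2\geq m^2$. Fix a splitting $X=X_1\cup_{Y'}X_2$, and write $Y'=Y\#n(S^1\times S^2)$, where $Y$ is the core. Let $S_1,\ldots,S_n\subset Y'$ be disjoint spheres of the form $\{\mathrm{pt}\}\times S^2$, one in each $S^1\times S^2$ summand. They have square zero in $X$, so they are nullhomologous in $X$ by (S2).

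\begin{thm}\label{degreethm}
If $b^+(X_1)\geq1$ and $b^+(X_2)\geq2$, then there is a spin$^c$ structure $\ft$ on $Y$ with one of the following properties.
\begin{enumerate}
\item[(a)] The class $c_1(\ft)$ is nontorsion and divisible by $m$, and $\HMred(Y,\ft)\neq0$.
\item[(b)] The class $c_1(\ft)$ is torsion, and $\HMred(Y,\ft)$ is nonzero in a degree $\delta$ such that, for some $k\in\Z$,
\[\left|\frac{m^2k}{N(Y)}-v(X_1)-4\delta\right|\leq2b_1(Y).\]
\end{enumerate}
\end{thm}
\begin{proof}
We first remove the $S^1\times S^2$ summands, at the cost of changing $X$. Choose disjoint neighborhoods $S_j\times D^2$ in which $Y'$ is the product of $S_j$ with a diameter. Let $Q$ be the closure of their complement, and let $X'$ be obtained from $Q$ by gluing in a copy of $D^3\times S^1$ for each $j$. The ends of the diameter cut $S^1$ into two arcs. This gives a splitting
\[X'=Z_1\cup_YZ_2,\]
in which $Z_i$ is diffeomorphic to $X_i$ with 3-handles attached along the $S_j$. These handles kill only classes in the radical of the intersection form, so $b^\pm(Z_i)=b^\pm(X_i)$.

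Because the $S_j$ are nullhomologous, the map $H_2(X)\to H_2(X,Q)\cong\Z^n$ is zero. Also $H_3(X,Q)=0$. Hence $H_2(Q)\cong H_2(X)$, and $H_1(Q)$ is free on the meridians of the spheres. The manifold $X'$ is obtained from $Q$ by attaching 3-handles along nullhomologous spheres, followed by 4-handles. Thus the circles $\gamma_j=\{0\}\times S^1$ form a basis of $H_1(X';\Z)$, and restriction to $Q$ identifies the groups $H^2$, the intersection forms and the spin$^c$ structures of $X$ and $X'$. We keep the names $K$ and $H$ on $X'$. Surgery on the $\gamma_j$ recovers $X$. By (S1) and $n$ applications of (S3), the invariant
\[\SW_{X'}(\fs;\gamma_1\wedge\cdots\wedge\gamma_n)\]
is nonzero for exactly two spin$^c$ structures, say $\fs_+$ and $\fs_-$, and $c_1(\fs_\pm)=\pm K$.

Next we find a nonzero relative invariant. Since $Y$ is connected, $H_1(X';\Q)$ is spanned by the images of $H_1(Z_1;\Q)$ and $H_1(Z_2;\Q)$. Let $a$ be the dimension of the first image. Then we can write
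\[\gamma_1\wedge\cdots\wedge\gamma_n=\alpha_1\wedge\alpha_2,\qquad\alpha_1\in\Lambda^aH_1(Z_1;\Q),\quad\alpha_2\in\Lambda^{n-a}H_1(Z_2;\Q).\]
The structures $\fs_+$ and $\fs_-$ cannot agree on both $Z_1$ and $Z_2$. If they did, $2K$ would lift to both $H^2(X',Z_1)$ and $H^2(X',Z_2)$, and its square would be zero. So when (F3) is applied to the restrictions of $\fs_+$, the sum has exactly one nonzero term. Consequently
\[\psi=\psi(Z_1,\fs_+|_{Z_1};\alpha_1)\neq0.\]
By (F2), $\psi$ lies in $\HMred(Y,\ft)$, where $\ft=\fs_+|_Y$ and $c_1(\ft)=mH|_Y$. If this class is not torsion, then (a) holds.

Suppose it is torsion, and let $\delta$ be the degree of $\psi$. Remark~\ref{squarermk}, applied to $H|_{Z_1}$, gives $(K|_{Z_1})^2=m^2k/N(Y)$ for some integer $k$. Put $b=b_1(Z_1)$, and let $\ell$ be the rank of $H_1(Y)\to H_1(Z_1)$. By Lefschetz duality and the exact sequence of $(Z_1,Y)$, we have $b_3(Z_1)=b-\ell$, and the radical of the intersection form of $Z_1$ has dimension $b_1(Y)-\ell$. Therefore
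\[\chi(Z_1)=1-2b+b_1(Y)+b^+(Z_1)+b^-(Z_1),\]
and (F4) becomes
\[4\delta=\frac{m^2k}{N(Y)}-v(X_1)-2b_1(Y)+4(b-a).\]
By the Mayer--Vietoris sequence, the kernel of $H_1(Z_1)\to H_1(X')$ lies in the image of $H_1(Y)$. Hence $0\leq b-a\leq b_1(Y)$, which gives (b).
\end{proof}

To deal with splittings in which one side has small $b^+$, we need to compare the values of $v$ on the two sides.

\begin{lemma}\label{addlemma}
For every splitting, $v(X)-4b_1(Y)\leq v(X_1)+v(X_2)\leq v(X)$.
\end{lemma}
\begin{proof}
Use real coefficients, and let $V_i\subset H_2(X)$ be the image of $H_2(X_i)$. The form on $V_i$ has $b^+(X_i)$ positive and $b^-(X_i)$ negative eigenvalues. By duality, a class is orthogonal to $V_1$ exactly when its image in $H_2(X,X_2)\cong H_2(X_1,Y')$ is zero. Thus $V_2=V_1^\perp$. The form on $H_2(X)$ is nondegenerate, so
\[b^\pm(X_1)+b^\pm(X_2)=b^\pm(X)-r,\qquad r=\dim(V_1\cap V_2).\]
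Hence $v(X_1)+v(X_2)=v(X)-4r$. By the Mayer--Vietoris sequence, $V_1\cap V_2$ is the image of $H_2(Y')$. This group has dimension $b_1(Y)+n$, and the $n$ independent classes $[S_j]$ map to zero. So $r\leq b_1(Y)$.
\end{proof}

\begin{prop}[Existence of a gap]\label{gapprop}
Suppose $c(Y)\leq c<m$. Then
\[v(X_1)\leq6c\qquad\text{or}\qquad v(X_1)\geq\frac{m^2}{c}-13c.\]
\end{prop}
\begin{proof}
Assume $v(X_1)>6c$, so that in particular $b^+(X_1)\geq1$. If $b^+(X_2)\leq1$, then $v(X_2)\leq5$. Since $c\geq1$, Lemma~\ref{addlemma} and \eqref{vX} give
\[v(X_1)\geq K^2-4-4c-5\geq m^2-13c\geq\frac{m^2}{c}-13c.\]
If $b^+(X_2)\geq2$, then Theorem~\ref{degreethm} applies. Alternative (a) is excluded because $c(Y)<m$. Alternative (b) puts $v(X_1)$ within $4c+2c$ of $m^2k/N(Y)$. As $v(X_1)>6c$, the integer $k$ is positive, and so $v(X_1)\geq m^2/c-6c$.
\end{proof}

\section{Sweeping out a surface of general type}\label{sweepsec}
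The main theorem combines two established ideas. The divisibility of the canonical class has been used to distinguish smooth structures on algebraic surfaces since the work of Friedman, Moishezon and Morgan \cite{FMM}. Manolescu \cite{Ma} followed a Floer-theoretic invariant along a chain of cobordisms in order to rule out certain decompositions of spin 4-manifolds along homology spheres. There are also related nonexistence theorems of Tange \cite{T} and Yasui \cite{Y}, which use Floer homology and the adjunction inequality, respectively. Those concern the smooth structures that can be produced by cutting and regluing, whereas we restrict the sweepouts of a given manifold.

\begin{thm}\label{mainthm}
Let $X$ be a simply connected minimal surface of general type whose canonical class is divisible by $m$. Then every generic Morse function on $X$ has a level component whose core $Y$ satisfies $c(Y)\geq m/6$.
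\end{thm}
\begin{proof}
Let $f\co X\to\R$ be a generic Morse function. It has finitely many diffeomorphism types of level components, and we let $c\geq1$ be the largest complexity of their cores. Suppose that $m>6c$. Then
\[v(X)=K^2-4>36c^2-4>6c.\]
In particular $b^+(X)>1$, so the results of Section~\ref{splitsec} apply. Lemma~\ref{treelemma} below produces a splitting along a level component with $6c<v(X_1)\leq16c$. On the other hand, Proposition~\ref{gapprop} gives $v(X_1)\geq m^2/c-13c>23c$ for any such splitting. This is a contradiction.
\end{proof}

In the next two lemmas, $X$, $f$ and $c$ are as in this proof. Choose one regular value between each pair of consecutive critical values, and cut $X$ along the corresponding levels. Call the resulting connected manifolds \emph{pieces}. A piece contains at most one critical point, so it has one of the following forms:
\begin{enumerate}
\item a 4-ball;
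\item a cobordism between two connected 3-manifolds, with at most one handle;
\item a product $(Y_1\sqcup Y_2)\times[0,1]$ with a 1-handle joining its two components.
\end{enumerate}
The third form comes from a critical point of index $1$ or $3$. Every level component separates $X$, so the complement of a piece has one component for each of its boundary components.

\begin{lemma}[Crossing a piece]\label{piecelemma}
Let $P$ be a piece, let $O$ be the closure of one component of $X\setminus P$, and let $A$ be the closure of $X\setminus O$. Suppose that $v\leq6c$ on the closure of each of the other components of $X\setminus P$. Then $v(A)\leq16c$.
\end{lemma}
\begin{proof}
In case (1), $A$ is a ball and $v(A)=0$.

In case (2), $A$ is obtained from the other complementary region by attaching at most one handle. A 1-handle or a 3-handle changes neither $b^+$ nor $b^-$. After a 2-handle is attached, the old $H_2$ is a subspace of codimension at most one in the new $H_2$. So $b^+$ increases by at most one and $b^-$ does not decrease. Thus $v(A)\leq6c+5\leq16c$.

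In case (3), let $O_1$, $O_2$ and $O_3$ be the complementary regions bounded by $Y_1$, $Y_2$ and $Y_1\#Y_2$. The closure of $X\setminus O_3$ is the boundary connected sum of $O_1$ and $O_2$, on which $v$ equals $v(O_1)+v(O_2)$. Lemma~\ref{addlemma} therefore gives
\[v(O_1)+v(O_2)+v(O_3)\geq v(X)-4c.\]
One of these three regions is $O$, and $v\leq6c$ on the other two. Hence $v(O)\geq v(X)-16c$. A second application of Lemma~\ref{addlemma} gives $v(A)\leq v(X)-v(O)\leq16c$.
\end{proof}

\begin{lemma}\label{treelemma}
Some level component of $f$ gives a splitting with $6c<v(X_1)\leq16c$.
\end{lemma}
\begin{proof}
Consider the finitely many regions of $X$ that are bounded by one of the level components along which we have cut. One of them is the complement of a ball around the global maximum, and on it $v$ equals $v(X)>6c$. Among the regions with $v>6c$, choose a region $X_1$ that is minimal under inclusion. Let $P\subset X_1$ be the piece adjacent to $\partial X_1$. The closures of the components of $X_1\setminus P$ are smaller regions of the same kind, so $v\leq6c$ on each of them. Now apply Lemma~\ref{piecelemma} with $A=X_1$.
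\end{proof}

\begin{cor}\label{cicor}
Let $\mathcal Y$ be a finite set of closed connected 3-manifolds. Up to diffeomorphism, only finitely many smooth complete intersection surfaces admit a generic Morse function all of whose level components have the form $Y\#n(S^1\times S^2)$ with $Y\in\mathcal Y$ and $n\geq0$. In particular, $X_d$ admits no such function when $d$ is large.
\end{cor}
\begin{proof}
A smooth complete intersection of multidegree $(d_1,\ldots,d_r)$ in $\CP^{r+2}$, with all $d_i\geq2$, is simply connected, and its diffeomorphism type depends only on the multidegree. Its canonical class is $m$ times the hyperplane class, where $m=\sum(d_i-1)-3$. For $m>0$ the canonical class is ample, so the surface is minimal and of general type. The cores of the members of $\mathcal Y$ have bounded complexity, so Theorem~\ref{mainthm} bounds $m$. This leaves finitely many multidegrees.
\end{proof}

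\begin{ex}
Neither high divisibility of $K$ nor a large value of $K^2$ is enough by itself. Consider the $n$-fold fiber sums of a fixed Lefschetz fibration over $S^2$, for $n\geq2$. Each consists of two fixed end pieces and $n-2$ copies of a fixed cobordism from $\Sigma\times S^1$ to itself, where $\Sigma$ is the fiber. Stacking fixed Morse functions on these pieces gives generic Morse functions whose levels come from one finite list. This applies to the elliptic surfaces $E(n)$, for which $K$ is divisible by $n-2$ but $K^2=0$. It also applies to the double covers of $\CP^1\times\CP^1$ branched along curves of bidegree $(6,2n)$, which are fiber sums of a genus two fibration \cite[Section~7.3]{GS}. For $n\geq3$ these are minimal surfaces of general type with $K^2=4(n-2)$, but $K$ takes the value $2$ on a fiber.
\end{ex}

\section{Refined estimates for homology spheres}\label{refinedsec}
Theorem~\ref{mainthm} does not say which of the quantities in Definition~\ref{cdef} must be large. For hypersurfaces it need not be the homological ones. By a theorem of Harer \cite{H}, $X_d$ has a handle decomposition with no 1-handles or 3-handles, so it is described by a framed link. When $d$ is odd the intersection form is diagonalizable, and handleslides make the linking matrix diagonal with entries $\pm1$. Attaching the 2-handles one at a time then gives a generic Morse function whose regular levels are all homology spheres. In this situation the Floer degrees must grow quadratically in $d$.

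Throughout this section $d\geq7$ and $m=d-4$, so that $v(X_d)=dm^2-4$. For a splitting of $X_d$ along a homology sphere $Y$, Theorem~\ref{degreethm} takes the following form.

\begin{lemma}\label{hslemma}
If $0<v(X_1)\leq m^2$, then $\HMred(Y)$ is nonzero in a degree $\delta$ with $4\delta+v(X_1)\in m^2\Z$.
\end{lemma}
\begin{proof}
We have $b^+(X_1)\geq1$. Lemma~\ref{addlemma} gives $v(X_2)\geq(d-1)m^2-4>5$, so $b^+(X_2)\geq2$. Since $H^2(Y;\Z)=0$, alternative (b) of Theorem~\ref{degreethm} holds, with $b_1(Y)=0$ and $N(Y)=1$.
\end{proof}

\begin{prop}[Kirby diagrams]
Let $d$ be odd, and let $L_1\cup\cdots\cup L_b$ be a framed link with diagonal linking matrix that describes a handle decomposition of $X_d$ with no 1-handles or 3-handles. Let $Y_j$ be the result of surgery on $L_1\cup\cdots\cup L_j$. Then the groups $\HMred(Y_j)$, taken together, are nonzero in at least $\lfloor m^2/5\rfloor$ different degrees, and one of these degrees has absolute value at least $(m^2-5)/8$.
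\end{prop}
\begin{proof}
Let $v_j$ be the value of $v$ on the union of the 0-handle and the first $j$ of the 2-handles. The sequence $v_j$ runs from $0$ to $dm^2-4$ by steps of $+5$ and $-1$. So every set of five consecutive integers in $\{1,\ldots,m^2\}$ contains some $v_j$. By Lemma~\ref{hslemma}, different values of $v_j$ in this range give different degrees, which proves the first claim. For the second, choose $j$ with $|v_j-m^2/2|\leq5/2$. The distance from $v_j$ to $m^2\Z$ is then at least $(m^2-5)/2$, and this is a lower bound for $|4\delta|$.
\end{proof}

Freedman and Taylor \cite{FT} proved that every orthogonal decomposition of the intersection form of a closed simply connected smooth 4-manifold is realized by a splitting along some homology sphere. Our last result shows that these homology spheres cannot be drawn from a finite list, even for hypersurfaces.

\begin{prop}[Freedman--Taylor splittings]
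Suppose $X_d=X_1\cup_YX_2$, where $Y$ is a homology sphere and the intersection form of $X_1$ has rank $2q$ and signature zero. If $1\leq q\leq m^2/8$, then $\HMred(Y)$ is nonzero in a degree of absolute value at least $q$.
\end{prop}
\begin{proof}
Here $v(X_1)=4q\leq m^2/2$, so the distance from $v(X_1)$ to $m^2\Z$ is $4q$. Apply Lemma~\ref{hslemma}.
\end{proof}

\begin{thebibliography}{FMM}
\bibitem[D]{D} S.~K. Donaldson, \emph{Polynomial invariants for smooth four-manifolds}, Topology \textbf{29} (1990), 257--315.
\bibitem[FS]{FS} R.~Fintushel and R.~J. Stern, \emph{Immersed spheres in 4-manifolds and the immersed Thom conjecture}, Turkish J. Math. \textbf{19} (1995), 145--157.
\bibitem[F]{F} M.~H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.
\bibitem[FT]{FT} M.~H. Freedman and L.~Taylor, \emph{$\Lambda$-splitting 4-manifolds}, Topology \textbf{16} (1977), 181--184.
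\bibitem[FMM]{FMM} R.~Friedman, B.~Moishezon and J.~W. Morgan, \emph{On the $C^\infty$ invariance of the canonical classes of certain algebraic surfaces}, Bull. Amer. Math. Soc. \textbf{17} (1987), 283--286.
\bibitem[GS]{GS} R.~E. Gompf and A.~I. Stipsicz, \emph{4-manifolds and Kirby calculus}, Grad. Stud. Math. 20, Amer. Math. Soc., 1999.
\bibitem[G1]{G1} M.~Gromov, \emph{Singularities, expanders and topology of maps. Part 1: Homology versus volume in the spaces of cycles}, Geom. Funct. Anal. \textbf{19} (2009), 743--841.
\bibitem[G2]{G2} M.~Gromov, \emph{Singularities, expanders and topology of maps. Part 2: From combinatorics to topology via algebraic isoperimetry}, Geom. Funct. Anal. \textbf{20} (2010), 416--526.
\bibitem[H]{H} J.~Harer, \emph{On handlebody structures for hypersurfaces in $\mathbb C^3$ and $\CP^3$}, Math. Ann. \textbf{238} (1978), 51--58.
\bibitem[IN]{IN} G.~Islambouli and P.~Naylor, \emph{Multisections of 4-manifolds}, Trans. Amer. Math. Soc. \textbf{377} (2024), 1033--1068.
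\bibitem[KM]{KM} P.~Kronheimer and T.~Mrowka, \emph{Monopoles and three-manifolds}, New Math. Monogr. 10, Cambridge Univ. Press, 2007.
\bibitem[MM]{MM} R.~Mandelbaum and B.~Moishezon, \emph{On the topological structure of non-singular algebraic surfaces in $\CP^3$}, Topology \textbf{15} (1976), 23--40.
\bibitem[Ma]{Ma} C.~Manolescu, \emph{On the intersection forms of spin four-manifolds with boundary}, Math. Ann. \textbf{359} (2014), 695--728.
\bibitem[Mo]{Mo} J.~W. Morgan, \emph{The Seiberg--Witten equations and applications to the topology of smooth four-manifolds}, Math. Notes 44, Princeton Univ. Press, 1996.
\bibitem[OS]{OS} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Higher type adjunction inequalities in Seiberg--Witten theory}, J. Differential Geom. \textbf{55} (2000), 385--440.
\bibitem[T]{T} M.~Tange, \emph{Non-existence theorems on infinite order corks}, Adv. Math. \textbf{429} (2023), 109176.
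\bibitem[W]{W} E.~Witten, \emph{Monopoles and four-manifolds}, Math. Res. Lett. \textbf{1} (1994), 769--796.
\bibitem[Y]{Y} K.~Yasui, \emph{Nonexistence of twists and surgeries generating exotic 4-manifolds}, Trans. Amer. Math. Soc. \textbf{372} (2019), 5375--5392.
\end{thebibliography}
\end{document}
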